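\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{On critical drifts with arbitrary divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We ask how much of the De Giorgi--Nash--Moser theory survives for the equation
\begin{equation}\label{model}
\partial_tu-\Delta u+b\cdot\nabla u=0
\end{equation}
in $n$ space dimensions when nothing is known about $b$ except the size of a scale-invariant norm.

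If $u$ solves \eqref{model}, then $u(\lambda x,\lambda^2t)$ solves it with the drift $\lambda b(\lambda x,\lambda^2t)$. The Lebesgue norms of $b$ preserved by this substitution are those of $L_p(L_q)$ with $2/p+n/q=1$, the outer norm being taken in time. For $p<\infty$ such a norm is small on short time intervals, and the Harnack inequality is known, see \cite{LSU,NU}. The endpoint $L_\infty(L_n)$ is of a different nature. It contains the fields $|t|^{-1/2}F(x/|t|^{1/2})$, which are equally large in all parabolic cylinders centered at the origin.

As far as we know, the Harnack inequality has been available in this class only under an additional hypothesis. One such hypothesis is smallness. Another is that $\sup_t|b(\cdot,t)|\in L_n$ (Chen \cite{Ch}), which excludes the fields just mentioned and brings the problem close to the elliptic one, treated by Stampacchia \cite{St} and Safonov \cite{Sa}. The most studied one is $\dv b=0$, or $\dv b\le0$ as in Nazarov and Ural'tseva \cite{NU}. Extending work of Osada \cite{Os}, Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ} proved the Harnack inequality and the Liouville theorem for divergence-free drifts in $L_\infty(BMO^{-1})$. See also \cite{FV}, and \cite{QX,FZ} for later developments. They point out in their introduction that without a condition on the divergence, the case $L_\infty(L_n)$ is missing from the theory.

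We settle this case. No smallness and no structure are needed. Moreover, for $n\ge3$ we determine exactly which scale-invariant, rearrangement-invariant spaces can replace $L_n$: all of them except weak $L_n$.

\begin{definition}
A \emph{critical space} is a rearrangement-invariant Banach function space $X$ on $\R^n$, in the sense of \cite{BS}, such that $\|\lambda f(\lambda\,\cdot)\|_X=\|f\|_X$ for all $\lambda>0$. We call $X$ \emph{admissible} if either $n\ge3$ and $|x|^{-1}\notin X$, or $n=2$ and $X=L_2$.
\end{definition}

Every critical space is contained in weak $L_n$, see \eqref{weak} below, and it coincides with weak $L_n$ exactly when it contains $|x|^{-1}$. Thus $L_n$ is admissible for every $n\ge2$, and so are the Lorentz spaces $L^{n,q}$ with $1\le q<\infty$ when $n\ge3$.

We allow the leading part to be as in \cite{SSSZ} and consider
\begin{equation}\label{eq}
\partial_tu-\dv(A\nabla u)+b\cdot\nabla u=0,\qquad A=a+d,
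\end{equation}
where $a$ is symmetric, $d$ is skew-symmetric, and for all $t$
\begin{equation}\label{hyp}
\nu\mathbb I\le a\le\nu^{-1}\mathbb I,\qquad \|d(\cdot,t)\|_{BMO}\le K,\qquad \|b(\cdot,t)\|_X\le K.
\end{equation}
This includes \eqref{model} when the drift is the sum of a divergence-free field in $L_\infty(BMO^{-1})$ and an arbitrary field in $L_\infty(X)$. For $z=(x,t)$ let $Q(z,r)=B(x,r)\times\,]t-r^2,t]$. When the equation is posed in such a cylinder, the $BMO$ norm is taken over its base and $b$ is extended by zero.

\begin{theorem}\label{main}
Let $X$ be admissible. For all $\nu,K>0$ there are $C,\alpha>0$, depending only on $n$, $X$, $\nu$ and $K$, with the following property. Let $A$, $b$ and $u$ be smooth and satisfy \eqref{eq} and \eqref{hyp} in $Q(z,R)$. Then
\begin{equation}\label{holder}
\osc_{Q(z,r)}u\le C\Big(\frac rR\Big)^\alpha\osc_{Q(z,R)}u\qquad\text{for }0<r\le R.
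\end{equation}
If $u\ge0$, then with $z_R=(x,t-R^2/2)$ we also have
\begin{equation}\label{harnack}
\sup_{Q(z_R,R/2)}u\le C\inf_{Q(z,R/2)}u.
\end{equation}
\end{theorem}

\begin{theorem}\label{liouville}
Let $X$ be admissible, and let $A$ and $b$ be smooth and satisfy \eqref{hyp} in $\R^n\times\,]-\infty,0]$. Then every bounded solution of \eqref{eq} in this set is constant.
\end{theorem}

Theorem \ref{main} is an a priori estimate. For rough coefficients it passes to the weak solutions obtained by approximation (Section \ref{s:rough}). Neither this restriction nor the exclusion of weak $L_n$ can be removed.

\begin{theorem}\label{sharp}
Let $n\ge2$.

(i) There are smooth drifts with $|b|\le(n+2)/|x|$ and smooth positive solutions of \eqref{model} in $Q(0,1)$ for which the constant in \eqref{harnack} is arbitrarily large.

(ii) There are a drift $b\in L_\infty(L_n)$ and a nonnegative weak solution $u\in L_\infty(L_2)\cap L_2(H^1)$ of \eqref{model} in $\R^n\times\,]-1,1[$ which is locally bounded away from the space-time origin and unbounded near it.
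\end{theorem}

Both examples are of a classical kind (compare \cite[Chapter I]{LSU}). The second one shows that Theorem \ref{main} cannot follow from any argument valid for all solutions in the energy class.

The same endpoint appears for the stochastic equation
\begin{equation}\label{sde}
dY_t=b(Y_t,t)\,dt+dW_t.
\end{equation}
It is well posed for $b\in L_p(L_q)$ with $2/p+n/q<1$ and $q\ge2$ (Krylov and R\"ockner \cite{KR}). For $n\ge3$ it is well posed for time-independent $b\in L_n$ (Krylov \cite{Kr}). R\"ockner and Zhao \cite{RZ} proved weak well-posedness on the critical line, but at the endpoint $L_\infty(L_n)$ they need an extra condition, such as smallness or a bound on $\dv b$. Solutions are known to be absent for a strong attracting drift $-cx/|x|^2$ \cite{BFGM}, which lies in weak $L_n$ and not in $L_n$. In view of Theorem \ref{main} one might expect this to be the only obstruction. It is not.

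\begin{theorem}\label{nosde}
For $n\ge2$ there is a Borel field $b\in L_\infty(0,1;L_n(\R^n))$ such that \eqref{sde} has no weak solution on $[0,1]$, whatever the law of $Y_0$. The field belongs to $L_\infty(X)$ for every critical space $X$.
\end{theorem}

As usual, a weak solution is required to satisfy $\int_0^1|b(Y_t,t)|\,dt<\infty$ almost surely.

Let us describe the proof of Theorem \ref{main}. Everything follows from a growth lemma: a nonnegative solution which is at least $1$ on half of a cylinder is at least $\delta$ at a later point. The logarithmic estimate of Moser \cite{Mo} bounds $\ln(1/u)$ by a heat potential of $|b|^2$. This suffices when the potential is bounded, as in the theory of Kato classes, but in our case it may diverge logarithmically. We show that, when cut off at a small scale $r$, the potential is much smaller than $\ln(1/r)$ on the boundaries of many nested cylinders. Now let $\delta$ be the best constant in the growth lemma for the given smooth coefficients. Applying the lemma at scale $r$ at a minimum point on each of these boundaries, we gain a small multiple of $\delta$ each time, and the gains add up to $2\delta$. The outcome is $\delta\ge\min\{2\delta,\delta_1\}$ with a universal $\delta_1>0$, which forces $\delta\ge\delta_1$. Chains of extremal points go back to Landis \cite{La} and Krylov and Safonov \cite{KS}. The point here is that the lemma applied along the chain is the one being proved.

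Section \ref{s:par} contains the proofs of Theorems \ref{main} and \ref{liouville}, apart from one step in dimension two. That step and Theorem \ref{sharp} are the subject of Section \ref{s:2d}. Theorem \ref{nosde} is proved in Section \ref{s:sde}.

\section{Estimates for parabolic equations}\label{s:par}

\subsection{Local set-up}

Positive constants $C$ and $c$ depend only on $n$, $X$, $\nu$ and $K$. We write $B(r)=B(0,r)$, $Q(r)=Q(0,r)$, and
\[
Q^-(z,r)=B(x,r)\times\,\big]t-\tfrac98r^2,\,t-r^2\big],\qquad \calK=\overline{B(2)}\times\big[-\tfrac12,0\big].
\]
``On half of $E$'' means on a subset of measure at least $|E|/2$. Conditions \eqref{hyp} are preserved by translations, by parabolic scaling, and by restriction to a smaller cylinder. Our main task is the following growth lemma.

\begin{proposition}\label{growth}
Let $X$ be admissible, and let $A$ and $b$ be smooth in $\overline{Q(4)}$ and satisfy \eqref{hyp}. Suppose that
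\begin{equation}\label{H}
u\ge0\ \text{ solves \eqref{eq} in }Q(4),\qquad u\ge1\ \text{ on half of }Q^-(0,1).
\end{equation}
Then $u\ge\delta_0$ on $\calK$, where $\delta_0\in\,]0,\frac12]$ depends only on $n$, $X$, $\nu$ and $K$.
\end{proposition}

Until its proof is complete, $A$ and $b$ are as in the proposition, with $b=0$ outside $Q(4)$.

Let $f^\sharp(|x|)$ be the radially decreasing rearrangement of $|f|$. By scale invariance $\|1_{B(r)}\|_X=r\|1_{B(1)}\|_X$, and therefore
\begin{equation}\label{weak}
f^\sharp(r)\le C\|f\|_X/r.
\end{equation}
For $n\ge3$ this implies
\begin{equation}\label{sets}
\int_E|b(x,t)|^2dx\le C|E|^{1-2/n}
\end{equation}
for every set $E\subset\R^n$ of positive measure. For $n=2$ and $X=L_2$, \eqref{sets} is the hypothesis itself. We measure the drift near $z$ by
\[
\mu_s(z)=s^{-n}\int_{Q(z,s)}|b|^2,\qquad P_r(z)=\int_r^1\mu_s(z)\,\frac{ds}s.
\]
These functions are continuous in $z$, and $\mu_s\le C$ by \eqref{sets}.

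From the theory of the equation without drift we use the mean value inequality. If $w\ge0$ is a locally Lipschitz weak subsolution of $\partial_t-\dv(A\nabla\,\cdot)$ in $Q(z,r)$, then
\begin{equation}\label{mv}
w(z)\le Cr^{-n-2}\int_{Q(z,r)}w.
\end{equation}
The Moser iteration in \cite[Section 2.2]{SSSZ} gives this with an $L_q$ mean on the right, and the standard interpolation argument lowers $q$ to $1$.

\subsection{An estimate of $\ln u$}

\begin{lemma}\label{log}
Let $u$ satisfy \eqref{H} and let $v=(\ln(1/u))_+$. Then
\begin{equation}\label{L1}
\int_{B(3)}v(x,t)\,dx\le C\qquad\text{for }-1\le t\le0.
\end{equation}
Moreover, there is $C_0=C_0(n,X,\nu,K)>0$ such that for all $z\in\calK$ and $0<r\le\frac18$,
\begin{equation}\label{half}
u\ge\exp\big(-C_0(1+P_r(z))\big)\qquad\text{on half of }Q^-(z,r).
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{L1} and show that the mean of $v$ over $Q^-(z,r)$ is at most $C(1+P_r(z))$. Chebyshev's inequality then gives \eqref{half}. By monotone convergence we may replace $u$ with $u+\eps$, so we assume that $u$ is bounded below by a positive constant.

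The function $g=\ln(1/u)$ satisfies $\partial_tg-\dv(A\nabla g)+a\nabla g\cdot\nabla g=-b\cdot\nabla g$. Using Young's inequality and passing to the positive part, we get in the weak sense
\begin{equation}\label{veq}
\partial_tv-\dv(A\nabla v)+\frac\nu2|\nabla v|^2\le\frac{|b|^2}{2\nu}.
\end{equation}

Take a radially nonincreasing cut-off function $\zeta\in C_0^\infty(B(4))$ equal to $1$ on $B(3)$, and put $I(t)=\int v\zeta^2dx$. When \eqref{veq} is tested with $\zeta^2$, we may subtract from $d$ its spatial mean, because a constant skew-symmetric matrix contributes nothing. The John--Nirenberg inequality and \eqref{sets} then give
\[
I'(t)+\frac\nu4\int|\nabla v|^2\zeta^2dx\le C_1.
\]
Let $\Theta$ be the set of $t\in[-\frac98,-1]$ for which $v(\cdot,t)$ vanishes on at least a quarter of $B(1)$. By \eqref{H}, $|\Theta|\ge\frac1{24}$. For $t\in\Theta$ the weighted Poincar\'e inequality \cite{Mo} yields $\int|\nabla v|^2\zeta^2dx\ge cI^2$. The function $J(t)=I(t)-C_1(t+2)$ is nonincreasing. If $J(-1)>0$, then $J>0$ and $J'\le-cJ^21_\Theta$ on $[-\frac98,-1]$, so that $1/J(-1)\ge c|\Theta|$. In either case $J\le C$ on $[-1,0]$, which proves \eqref{L1}.

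Next, let $G(z,z')$ be the Dirichlet Green function of $\partial_t-\dv(A\nabla\,\cdot)$ in $B(3)\times\,]-1,0]$, and set
\[
V(z)=\frac1{2\nu}\int G(z,z')|b(z')|^2dz'.
\]
By \eqref{veq}, $(v-V)_+$ is a subsolution, and it does not exceed $v$. So \eqref{mv} and \eqref{L1} give $v\le V+C$ on $\calK'=\overline{B(5/2)}\times[-\frac34,0]$.

For $z\in\calK'$ and $t'<t$, let $\varrho$ be the smaller of $1$ and $\max\{|x-x'|,\sqrt{t-t'}\}$. The function $G(\cdot,z')$, extended by zero to times before $t'$, is a solution in $Q(z,\varrho/4)$, and its spatial integrals are at most $1$. By \eqref{mv},
\[
G(z,z')\le C\varrho^{-n}=C\Big(1+n\int_0^1s^{-n}1_{Q(z,s)}(z')\,\frac{ds}s\Big).
\]
Consequently
\begin{equation}\label{pot}
v\le C+C\int_0^1\mu_s\,\frac{ds}s\qquad\text{on }\calK'.
\end{equation}

Now let $z\in\calK$ and average \eqref{pot} over $Q^-(z,r)\subset\calK'$. If $s\ge r$ and $z'\in Q^-(z,r)$, then $Q(z',s)\subset Q(z,2s)$, so $\mu_s(z')\le2^n\mu_{2s}(z)$. These scales contribute at most $C(1+P_r(z))$. If $s<r$, Fubini's theorem bounds the mean of $\mu_s$ by
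\[
Cr^{-n-2}s^2\int_{Q(z,2r)}|b|^2\le C(s/r)^2.
\]
These scales contribute at most $C$.
\end{proof}

Call a point $z$ \emph{$r$-good} if
\[
C_0(1+P_r(z))\le\ln\frac1{256\,r}.
\]
We use this notion only for $r<\frac1{256}$. It depends on $b$ and not on $u$. By Lemma \ref{log}, every $u$ satisfying \eqref{H} obeys
\begin{equation}\label{good}
u\ge256\,r\ \text{ on half of }Q^-(z,r)\qquad\text{whenever $z\in\calK$ is $r$-good.}
\end{equation}

\subsection{Good radii and good times}

The first lemma uses only \eqref{sets}. It expresses the fact that in a short time the drift cannot be large near many different spheres.

\begin{lemma}\label{radii}
There is $\rho=\rho(n,X,\nu,K)\in\,]0,\frac1{256}[$ such that the closed set
\[
S=\{s\in[0,1]:\ (x,t)\text{ is $\rho$-good whenever }|x|=s,\ -\rho\le t\le0\}
\]
has measure at least $\frac12$.
\end{lemma}

\begin{proof}
Let $0<\rho\le r\le1$, and let $F_r(s)$ be the maximum of $\mu_r(x,t)$ over $|x|=s$, $-\rho\le t\le0$. Divide $[0,1]$ into $\lceil1/r\rceil$ equal closed intervals, and choose a point $z_i$ at which $\mu_r$ realizes the maximum of $F_r$ over the $i$-th interval. The cylinders $Q(z_i,r)$ have bounded overlap. Their union $E$ has measure at most $Cr^{n+1}$ and lies in a time interval of length $\rho+r^2$. By \eqref{sets} and H\"older's inequality in time,
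\[
\int_0^1F_r(s)\,ds\le Cr^{1-n}\int_E|b|^2\le Cr^{1-n}(\rho+r^2)^{2/n}|E|^{1-2/n}\le C\Big(r+\frac\rho r\Big)^{2/n}.
\]
The integral of the right-hand side over $[\rho,1]$ with respect to $dr/r$ is at most a constant $C_2$ independent of $\rho$. Hence, for $s$ in a set of measure at least $\frac12$, we have $P_\rho(x,t)\le2C_2$ whenever $|x|=s$ and $-\rho\le t\le0$. It remains to define $\rho$ by $256\rho=\exp(-C_0(1+2C_2))$.
\end{proof}

We fix this $\rho$ from now on. The next lemma is where the assumption $|x|^{-1}\notin X$ enters.

\begin{lemma}\label{times}
Let $n\ge3$. There is $\sigma=\sigma(n,X,\nu,K)\in\,]0,\rho]$ such that the closed set
\[
T=\{\tau\in[0,\rho]:\ (x,-\tau)\text{ is $\sigma$-good for every }x\}
\]
has measure at least $\rho/2$.
\end{lemma}

\begin{proof}
For $L>1$ let $1/\eps(L)$ be the norm in $X$ of $|x|^{-1}1_{\{1<|x|<L\}}$. By scale invariance the annulus may be replaced with $\{L^{-1/2}<|x|<L^{1/2}\}$. The Fatou property, which is part of the definition in \cite{BS}, and the assumption $|x|^{-1}\notin X$ show that $\eps(L)\to0$ as $L\to\infty$.

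We claim that for $f\in X$ and $r_0>0$,
\begin{equation}\label{few}
\int_{r_0}^{Lr_0}f^\sharp(s)\,ds\le2\,\eps(L)\,\|f\|_X\ln L.
\end{equation}
Indeed, let $g(x)=\int_{r_0/L}^{Lr_0}f^\sharp(\lambda|x|)\,d\lambda$. Minkowski's inequality and scale invariance give $\|g\|_X\le2\|f\|_X\ln L$. On the other hand, a change of variable shows that $g(x)\ge|x|^{-1}\int_{r_0}^{Lr_0}f^\sharp$ for $1<|x|<L$. This proves \eqref{few}.

Put $M(r,t)=\sup_xr^{2-n}\int_{B(x,r)}|b(y,t)|^2dy$ and $f=|b(\cdot,t)|$. By rearrangement and \eqref{weak},
\[
M(r,t)\le Cr^{2-n}\int_0^rf^\sharp(s)s^{n-2}ds=Cr\int_0^1f^\sharp(\theta r)\theta^{n-2}d\theta.
\]
Since $n\ge3$, it follows from \eqref{few} that for every $t$ and $0<\sigma\le\rho$,
\[
\int_\sigma^1M(r,t)\,\frac{dr}r\le C\int_0^1\theta^{n-3}\int_{\theta\sigma}^\theta f^\sharp(s)\,ds\,d\theta\le C\eps(1/\sigma)\ln\frac1\sigma.
\]
For $r\le\rho$ we bound $\sup_x\mu_r(x,t)$ by the mean of $M(r,\cdot)$ over $[t-r^2,t]$, and for $r>\rho$ we use $\mu_r\le C$. This gives
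\[
\frac1\rho\int_{-\rho}^0\sup_xP_\sigma(x,t)\,dt\le C\ln\frac1\rho+C\eps(1/\sigma)\ln\frac1\sigma.
\]
The right-hand side is $o(\ln(1/\sigma))$ as $\sigma\to0$. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{The growth lemma}\label{s:growth}

With the coefficients fixed, let $\delta$ be the infimum of $w(z)$ over all cylinders $Q(z,4r)\subset Q(4)$ and all nonnegative solutions $w$ of \eqref{eq} in $Q(z,4r)$ such that $w\ge1$ on half of $Q^-(z,r)$. Clearly $\delta\le1$.

We also have $\delta>0$. To see this, rescale $Q(z,4r)$ to $Q(4)$. As $r\le1$, this does not increase $\sup|b|$, so $P_s(0)\le C\sup|b|^2$ for all $s\in\,]0,1]$. Letting the radius tend to zero in \eqref{half}, we obtain by continuity $w(z)\ge\exp(-C-C\sup|b|^2)$.

The proposition reduces to the following statement.

\begin{lemma}\label{improve}
There is $\delta_1=\delta_1(n,X,\nu,K)>0$ such that $u(0)\ge\min\{2\delta,\delta_1\}$ for every $u$ satisfying \eqref{H}.
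\end{lemma}

\begin{proof}[Proof for $n\ge3$]
We take $\delta_1=128\,\sigma$, assume that $u(0)\le\delta_1$, and show that $u(0)\ge2\delta$.

We construct increasing cylinders $Z_j=\{|x|\le s_j,\ -\tau_j\le t\le0\}$ with $s_j\in S$ and $\tau_j\in T$, starting from $s_0=\min S$ and $\tau_0=\min T$. Given $Z_j$, let $m_j=\min_{Z_j}u$, so that $0\le m_j\le u(0)$. By the minimum principle, $m_j$ is attained at a point $z_j=(x_j,t_j)$ with $|x_j|=s_j$ or $t_j=-\tau_j$. (This is trivial if $s_j=0$ or $\tau_j=0$.) Put $r_j=\rho$ if $|x_j|=s_j$ and $r_j=\sigma$ otherwise. In both cases $z_j$ lies in $\calK$ and is $r_j$-good. Define
\[
s_{j+1}=\min\{s\in S:s\ge s_j+4r_j\},\qquad \tau_{j+1}=\min\{\tau\in T:\tau\ge\tau_j+16r_j^2\},
\]
and stop at the first index $j=N$ for which one of these two sets is empty.

Let $j<N$. Then $Q(z_j,4r_j)\subset Z_{j+1}$, so $u-m_{j+1}$ is a nonnegative solution in $Q(z_j,4r_j)$. By \eqref{good}, it is at least $256r_j-128\sigma\ge128r_j$ on half of $Q^-(z_j,r_j)$. The definition of $\delta$ gives
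\begin{equation}\label{gain}
m_j-m_{j+1}=u(z_j)-m_{j+1}\ge128\,\delta\,r_j.
\end{equation}

If the construction stops because of $S$, then the intervals $[s_j,s_j+4r_j]$ with $j\le N$ cover $S$, and $\sum_{j\le N}r_j\ge\frac18$ by Lemma \ref{radii}. If it stops because of $T$, then in the same way Lemma \ref{times} gives
\[
\frac\rho2\le16\sum_{j\le N}r_j^2\le16\rho\sum_{j\le N}r_j.
\]
In either case $\sum_{j<N}r_j\ge\frac1{32}-\rho\ge\frac1{64}$. Adding the inequalities \eqref{gain}, we obtain $u(0)\ge m_0-m_N\ge2\delta$.
\end{proof}

The case $n=2$ of Lemma \ref{improve} is proved in Section \ref{s:2d}. The rest of this section applies to all $n\ge2$.

\begin{proof}[Proof of Proposition \ref{growth}]
Take any cylinder and any solution $w$ competing in the definition of $\delta$, and rescale the cylinder to $Q(4)$. The infimum associated with the rescaled coefficients is at least $\delta$, since it is taken over fewer cylinders. Lemma \ref{improve} therefore gives $w(z)\ge\min\{2\delta,\delta_1\}$. Hence
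\[
\delta\ge\min\{2\delta,\delta_1\},
\]
and since $0<\delta\le1$, it follows that $\delta\ge\delta_1$.

Now let $u$ satisfy \eqref{H} and let $z\in\calK$. Since $P_{1/8}\le C$, Lemma \ref{log} shows that $u\ge c$ on half of $Q^-(z,\frac18)$. As $Q(z,\frac12)\subset Q(4)$, we conclude that $u(z)\ge c\,\delta_1$.
\end{proof}

\subsection{Harnack inequality and Liouville theorem}

The remaining steps are standard, see \cite{KS,DB}.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $Q(z,R)=Q(1)$. We apply Proposition \ref{growth} in cylinders $Q(z',4r)$ whose closures lie in $Q(1)$. Let $m$ and $M$ be the infimum and supremum of $u$ in such a cylinder. One of the solutions $u-m$ and $M-u$ is at least $(M-m)/2$ on half of $Q^-(z',r)$. Hence
\[
\osc_{Q(z',r/2)}u\le\Big(1-\frac{\delta_0}2\Big)\osc_{Q(z',4r)}u,
\]
and \eqref{holder} follows by iteration.

Let $u\ge0$, and write $D(y,s,r)=B(y,r)\times\,]s-r^2/8,s]$. Proposition \ref{growth}, applied in $Q((y,s+r^2),4r)$, gives
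\begin{equation}\label{expand}
\inf_{D(y,s+r^2,2r)}u\ge\delta_0\inf_{D(y,s,r)}u.
\end{equation}
Fix $z_1\in B(\frac12)\times\,]-\frac34,-\frac12]$ and $z_2\in Q(\frac12)$. We must show that $u(z_2)\ge cu(z_1)$, and we may assume $u(z_1)>0$.

Put $\gamma=\log_2(1/\delta_0)$ and $r_0=\frac1{100}$. Choose $\theta\in[0,r_0[$ maximizing the product of $(r_0-\theta)^\gamma$ and the maximum of $u$ over $\{|x-x_1|\le\theta,\ 0\le t_1-t\le\theta^2\}$. Let $z_*=(x_*,t_*)$ be a point where that maximum is attained, and let $\ell=(r_0-\theta)/2$. Then
\[
u(z_*)\ge\Big(\frac{r_0}{2\ell}\Big)^\gamma u(z_1),\qquad u\le2^\gamma u(z_*)\ \text{ in }Q(z_*,\ell).
\]
By \eqref{holder}, $u\ge u(z_*)/2$ on $D(x_*,t_*,c\ell)$. Apply \eqref{expand} $k$ times, where $2^kc\ell\in\,]r_0/2,r_0]$. Since $\delta_0^k=2^{-k\gamma}\ge(c\ell/r_0)^\gamma$, we find that $u\ge cu(z_1)$ on $D(x_*,s,r_0/2)$ for some $s\in[t_*,t_*+r_0^2]$.

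We have $\frac15\le t_2-s\le1$. Choose $r\in[r_0/4,r_0/2]$ so that $(t_2-s)/r^2$ is an integer, and apply \eqref{expand} that many times with this fixed $r$. At each step the center may be moved by a distance up to $r$, so we can follow the segment from $x_*$ to $x_2$. All the cylinders involved have closures in $Q(1)$, and the number of steps is bounded. Thus $u(z_2)\ge cu(z_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $R\to\infty$ in \eqref{holder}.
\end{proof}

\subsection{Rough coefficients}\label{s:rough}

Let $A_k$ and $b_k$ be smooth, satisfy \eqref{hyp} with fixed constants, and converge to $A$ and $b$ locally in $L_2$. For measurable coefficients satisfying \eqref{hyp} in the whole space, mollification provides such a sequence. Let $u_k$ be corresponding solutions which are uniformly bounded, for example because they have the same bounded initial and boundary data.

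By \eqref{holder}, a subsequence converges locally uniformly to a function $u$. Testing the equation with $u_k\zeta^2$ and using the bound on $u_k$, \eqref{sets} and the John--Nirenberg inequality, we see that $\nabla u_k$ is locally bounded in $L_2$. Hence $u$ is a weak solution of \eqref{eq}. It is locally H\"older continuous, and it satisfies \eqref{harnack} if $u_k\ge0$. We do not know whether the limit can depend on the approximation.

\section{The growth lemma in 2D and two counterexamples}\label{s:2d}

In the plane, a drift concentrated in a tiny disc contributes equally to $\mu_s$ at all larger scales, and the proof of Lemma \ref{times} breaks down. We replace that lemma with an estimate for the adjoint equation.

\begin{proof}[Proof of Lemma \ref{improve} for $n=2$]
Since $u(0)\ge\delta$, we may assume that $\delta\le32\rho$, provided we choose $\delta_1\le32\rho$. Take $\chi\in C_0^\infty(B(2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(\frac32)$. Let $h$ solve \eqref{eq} in $B(2)\times\,]-\rho,0]$ with initial value $\chi$ and zero lateral values. Then $0\le h\le1$. Setting $h=1$ for $t\le-\rho$, we obtain a solution in $B(\frac32)\times\,]-1,0]$. We claim that
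\begin{equation}\label{side}
u(0)\ge4\delta\,(1-h(0)).
\end{equation}

Suppose not. Then $w=u+4\delta h$ satisfies $w(0)<4\delta\le128\rho$. Let $s_0=\min S$ and $s_{j+1}=\min\{s\in S:s\ge s_j+4\rho\}$, and let $N$ be the last index for which $s_N$ is defined. By Lemma \ref{radii}, $4\rho(N+1)\ge\frac12$, so $N\rho\ge\frac1{16}$. Let $m_j$ be the minimum of $w$ over $\{|x|\le s_j,\ -\frac12\le t\le0\}$. We have $m_j<4\delta$, while $w\ge4\delta$ for $t\le-\rho$. So the minimum is attained at a point $z_j$ of the lateral boundary with $t_j>-\rho$, and this point is $\rho$-good.

For $j<N$ the solution $w-m_{j+1}$ is nonnegative in $Q(z_j,4\rho)$. By \eqref{good} and $w\ge u$, it is at least $128\rho$ on half of $Q^-(z_j,\rho)$. Thus $m_j-m_{j+1}\ge128\delta\rho$. Summation gives $w(0)\ge8\delta$, a contradiction. This proves \eqref{side}.

If $h(0)\le\frac12$, then $u(0)\ge2\delta$ and we are done. Assume that $h(0)>\frac12$. Let $p(y,s)$ be the Dirichlet Green function of \eqref{eq} in $B(2)$ with pole $(y,s)$, evaluated at the space-time origin. For $-\rho\le s<0$ we have $h(0)=\int p\,h\,dy$, and by the maximum principle
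\[
\frac12\le\int_{B(2)}p(y,s)\,dy\le1,\qquad u(0)\ge\int_{B(2)}p(y,s)u(y,s)\,dy.
\]
The function $p$ vanishes on $\partial B(2)$ and solves $\partial_sp+\dv(A^{\mathsf T}\nabla p+bp)=0$. Hence, with $g=\ln(1+p)$,
\[
\frac d{ds}\int_{B(2)}(p-g)\,dy=\int_{B(2)}\frac{(A^{\mathsf T}\nabla p+bp)\cdot\nabla p}{(1+p)^2}\,dy\ge\frac\nu2\int_{B(2)}|\nabla g|^2dy-\frac{K^2}{2\nu}.
\]
Since $0\le\int(p-g)\,dy\le1$, there is $s\in[-\rho,-\rho/2]$ for which $\|\nabla g(\cdot,s)\|_{L_2}\le C$. Trudinger's inequality then gives $\|p(\cdot,s)\|_{L_2}\le C$.

By \eqref{L1}, the set where $u(\cdot,s)<e^{-\Lambda}$ has measure at most $C/\Lambda$ in $B(2)$. The integral of $p(\cdot,s)$ over this set is thus at most $C\Lambda^{-1/2}$, which is less than $\frac14$ for a suitable $\Lambda=\Lambda(\nu,K)$. Therefore $u(0)\ge e^{-\Lambda}/4$, and the lemma holds with $\delta_1=\min\{32\rho,e^{-\Lambda}/4\}$.
\end{proof}

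\begin{proof}[Proof of Theorem \ref{sharp}]
(i) For $\eps>0$ let
\[
u=(\eps^2+|x|^2)^2+4n\eps^2(t+1),\qquad b=\frac{(n+2)\,x}{\eps^2+|x|^2}.
\]
Then $\Delta u=4n\eps^2+4(n+2)|x|^2=\partial_tu+b\cdot\nabla u$. With $z=0$ and $R=1$, the supremum in \eqref{harnack} is at least $\frac1{16}$, while $u(0,0)\to0$ as $\eps\to0$.

(ii) Fix $0<\beta<n/4$. Choose a smooth positive radial function $U(r)$ on $\R^n$ with $U'<0$ for $r>0$, equal to $1-\beta r^2/(2n)$ for small $r$ and to $r^{2\beta-n}e^{-r^2/4}$ for large $r$. Define
\[
f=\frac{\Delta U+\frac12rU'+\beta U}{U'}.
\]
Near the origin the numerator is $O(r^2)$, so $f=O(r)$. For large $r$ the numerator equals $e^{-r^2/4}\Delta(r^{2\beta-n})$, so $f=O(r^{-3})$. Hence $f\in L_n(\R^n)$. For $t>0$ set
\[
u=t^{-\beta}U\Big(\frac{|x|}{\sqrt t}\Big),\qquad b=\frac1{\sqrt t}\,f\Big(\frac{|x|}{\sqrt t}\Big)\frac x{|x|},
\]
and let $u$ and $b$ vanish for $t\le0$. Then $b\in L_\infty(L_n)$, and \eqref{model} holds for $t\neq0$. For $t>0$ the squared $L_2$ norms of $u(\cdot,t)$ and $\nabla u(\cdot,t)$ are constant multiples of $t^{n/2-2\beta}$ and $t^{n/2-2\beta-1}$. So $u$ lies in the energy class and $u(\cdot,t)\to0$ in $L_2$ as $t\downarrow0$. It is therefore a weak solution across $t=0$. It is locally bounded away from the origin, and $u(0,t)=t^{-\beta}$ for $t>0$.
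\end{proof}

\section{A counterexample for the stochastic equation}\label{s:sde}

At each time, the drift in Theorem \ref{nosde} is a single smooth trap centered at the origin. Its radius shrinks to zero near a Cantor set of times. We show that a solution would be caught in so many small traps that $\int|b|\,dt$ would diverge.

Weak solutions are taken on a filtered space $(\Omega,\calF_t,\bbP)$ carrying an $\calF_t$-Brownian motion $W$. All drifts in this section satisfy $x\cdot b\le0$. By It\^o's formula, $|Y_t|^2+n(t_1-t)$ is then a nonnegative local supermartingale on $[t_0,t_1]$, so
\begin{equation}\label{max}
\bbP\Big(\sup_{t_0\le t\le t_1}|Y_t|\ge\Lambda\,\Big|\,\calF_{t_0}\Big)\le\frac{|Y_{t_0}|^2+n(t_1-t_0)}{\Lambda^2}.
\end{equation}
Fix $R\ge12$ with $144(n+1)/R^2\le\frac18$.

\begin{lemma}\label{trap}
There is $F\in C_0^\infty(\R^n;\R^n)$ with $x\cdot F\le0$ such that for every starting point $|Y_0|\le R$, the solution of $dY_t=F(Y_t)\,dt+dW_t$ satisfies
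\[
\bbP\Big(|Y_1|\le1\ \text{ and }\ \int_0^1|F(Y_t)|\,dt\ge1\Big)\ge\frac{11}{12}.
\]
\end{lemma}

\begin{proof}
Let $F(x)=-L\chi(x/L)x$, where $\chi\in C_0^\infty$ is nonnegative and equals $1$ on the unit ball. By \eqref{max}, $Y$ stays in $B(L)$ up to time $1$ with probability at least $1-(R^2+n)/L^2$. On that event it coincides with an Ornstein--Uhlenbeck process whose second moment at time $t$ is at most $R^2e^{-2Lt}+n/(2L)$. Hence, for each $t\in\,]0,1]$, $Y_t\to0$ in probability as $L\to\infty$, uniformly in $Y_0$. Moreover, for every $k$,
\[
\int_0^1|F(Y_t)|\,dt\ge\sum_{i=2}^k\big|W_{i/k}-W_{(i-1)/k}\big|-2\sum_{i=1}^k|Y_{i/k}|.
\]
Choose $k$ so that the first sum exceeds $2$ with probability at least $\frac{23}{24}$, and then take $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nosde}]
Divide $[0,1[$ into $144$ equal half-open intervals. Call the odd-numbered ones its \emph{gaps} and the even-numbered ones its \emph{children}, so that each of the $72$ children is immediately preceded by a gap of the same length. Repeat the division inside every child, and continue indefinitely. We refer to $[0,1[$ and to all its descendants as \emph{blocks}. The gaps of all generations are disjoint. If $t$ lies in a gap of length $\ell$, put
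\[
b(x,t)=\ell^{-1/2}F(\ell^{-1/2}x),
\]
and put $b=0$ at the remaining times. Then $x\cdot b\le0$, and $\|b(\cdot,t)\|_X\le\|F\|_X$ for every critical space $X$.

Suppose that $Y$ is a weak solution, and write $\mathcal A(I)=\int_I|b(Y_t,t)|\,dt$. On a gap the drift is Lipschitz, so the conditional law of $Y$ there, given the past, is determined by its value at the left endpoint. After scaling, Lemma \ref{trap} says the following.
\begin{itemize}
\item[($*$)] If $|Y|\le R\sqrt\ell$ at the beginning of a gap $I$ of length $\ell$, then with conditional probability at least $\frac{11}{12}$ we have $\mathcal A(I)\ge\sqrt\ell$, and $|Y|\le\sqrt\ell$ at the end of $I$.
\end{itemize}

We claim that for every $j\ge0$ and every block $I$ with left endpoint $t_I$,
\begin{equation}\label{ind}
\bbP\Big(\mathcal A(I)\ge\frac{3^j}{12}\sqrt{|I|}\ \Big|\ \calF_{t_I}\Big)\ge\frac34\qquad\text{on the event }\big\{|Y_{t_I}|\le\sqrt{|I|}\big\}.
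\end{equation}
Let $\ell=|I|/144$, so that $\sqrt{|I|}=12\sqrt\ell\le R\sqrt\ell$. The case $j=0$ follows from ($*$) applied to the first gap of $I$.

Assume \eqref{ind} for some $j$ and all blocks. Condition on $\calF_{t_I}$, on the event in \eqref{ind}. By \eqref{max} and the choice of $R$, we have $|Y|\le R\sqrt\ell$ throughout $I$ with probability at least $\frac78$. Let $I_1,\dots,I_{72}$ be the children of $I$, and let $\xi_i$ be the indicator of the event
\[
\Big\{|Y|\le R\sqrt\ell\text{ at the beginning of the $i$-th gap, and }\mathcal A(I_i)<\frac{3^j}{12}\sqrt\ell\Big\}.
\]
This variable is determined by the end of $I_i$. By ($*$) and the induction hypothesis, its conditional expectation at the beginning of the $i$-th gap is at most $\frac1{12}+\frac14=\frac13$. Thus $\sum\xi_i$ is at most $24$ plus a sum of martingale differences with total variance at most $72/4=18$. By Chebyshev's inequality, $\sum\xi_i\ge36$ with probability at most $18/12^2=\frac18$. So with probability at least $\frac34$ there are $36$ children with $\mathcal A(I_i)\ge3^j\sqrt\ell/12$, and then
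\[
\mathcal A(I)\ge36\cdot\frac{3^j}{12}\cdot\frac{\sqrt{|I|}}{12}=\frac{3^{j+1}}{12}\sqrt{|I|}.
\]
This proves \eqref{ind}.

Finally, let $I$ be the first child of $[0,1[$. The drift is bounded before $t_I$, so by Girsanov's theorem the event $\{|Y_{t_I}|\le\sqrt{|I|}\}$ has positive probability for any initial law. Letting $j\to\infty$ in \eqref{ind}, we find that $\mathcal A(I)=\infty$ with positive probability. This contradicts the definition of a weak solution.
\end{proof}

\end{document}
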